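\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{A homotopy ribbon disc whose exterior is not aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a locally flat homotopy ribbon disc in the $4$-ball whose group is virtually free and has torsion; hence exteriors of homotopy ribbon discs need not be aspherical. No ribbon disc has this group, which answers a question of Friedl and Teichner.
\end{abstract}
\maketitle

Let $K\subset S^3$ be a knot, let $D\subset B^4$ be a locally flat disc with boundary $K$, and let $W=B^4\setminus\nu D$ be its exterior. The disc is \emph{homotopy ribbon} if the map
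\[
\pi_1(S^3\setminus K)\longrightarrow\pi_1(W)
\]
is onto. Ribbon discs have this property, and following work of Casson and Gordon \cite{CG83} it has become the standard substitute for the ribbon condition in the topological category. The \emph{asphericity problem} for homotopy ribbon discs asks whether $W$ must be aspherical. For ribbon discs the problem goes back to Gordon \cite{Go81} and Howie \cite{Ho85}; there it is a case of Whitehead's asphericity conjecture, a proof of which has been announced in \cite{Wh26}. For homotopy ribbon discs, Conway and Powell \cite{CP21} proved asphericity when $\pi_1(W)$ is $\Z$ or $BS(1,2)$. Conway's classification results for other groups \cite{Co24} take it as a hypothesis.

We show that the answer is negative. We write $[u,v]=uvu^{-1}v^{-1}$, and we denote the lower central series of a group $J$ by $\gamma_1J=J$ and $\gamma_{i+1}J=[J,\gamma_iJ]$.

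\begin{theorem}\label{thm:disc}
There is a ribbon knot $K\subset S^3$ that bounds a locally flat homotopy ribbon disc $D\subset B^4$ whose exterior $W$ has fundamental group
\[
G=\langle a,b,c,t\mid a^2=1,\ aba^{-1}=b^2,\ bcb=cbc,\ t(bc)^3t^{-1}=a\rangle .
\]
This group is an HNN extension of $S_3*_{C_3}\SL_2(3)$ over $C_2$. In particular, $G$ has torsion and $W$ is not aspherical.
\end{theorem}

\begin{proof}
Put $z=(bc)^3$; this is central in the braid group $\langle b,c\mid bcb=cbc\rangle$. The first two relations of $G$ present $S_3$, with $b$ of order $3$. The group $\langle b,c\mid b^3=1,\ bcb=cbc\rangle$ is $\SL_2(3)$, with $b=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $c=\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ and $z=-I$; see \cite[Chapter 6]{CM80}. So $G$ is obtained from $S_3*_{\langle b\rangle}\SL_2(3)$ by adjoining a stable letter that conjugates the involution $z$ to the involution $a$. An aspherical manifold has torsion-free fundamental group, so it remains only to construct the disc. We shall start with a ribbon disc whose group maps onto $G$, and kill the kernel without changing the boundary or the Euler characteristic of the exterior.

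\smallskip\noindent\emph{Step 1: a ribbon disc.}
Let $j=25^4+1$ and $N=3^j$, and put
\[
H=\langle a,b,c,t\mid aba^{-1}=b^2,\ bcb=cbc,\ tz^Nt^{-1}=a\rangle,\qquad w=a^2\in H.
\]
Since $N$ is odd, $H/\ncl{w}=G$.

If we set $t=1$, then the last two relations of $H$ make $a$ central. Hence, by multiplying the first relator by conjugates of the other two and their inverses, we can make it congruent to $b^{-1}$ modulo $\ncl{t}$ in the free group on $a,b,c,t$. In the same way we can then make the second relator congruent to $c^{-1}$, and the third to $a^{-1}$. The new relations express $a$, $b$ and $c$ as words in finitely many conjugates $t_1,\dots,t_m$ of $t$. Introducing these conjugates as generators and eliminating $a,b,c$, we obtain
\[
H=\langle t,t_1,\dots,t_m\mid t_i=g_itg_i^{-1}\ \ (1\le i\le m)\rangle
\]
for some words $g_i$ in $t,t_1,\dots,t_m$. Such a presentation is realised by a ribbon disc $D_0\subset B^4$: take a trivial link with meridians $t,t_1,\dots,t_m$ and join its components by $m$ bands that follow the words $g_i$ (see \cite{Ho85}). Let $K=\partial D_0$ and let $M$ be the exterior of $D_0$. Then $M$ is a smooth spin manifold with $\pi_1(M)=H$ and $\chi(M)=0$, and $\pi_1(S^3\setminus K)\to H$ is onto.

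Let $J\le H$ be generated by the elements $gwg^{-1}$ with $g\in\langle b,c\rangle$. The first relation of $H$ gives
\[
[w,b]=b^3,\qquad [w,b^3]=b^9 .
\]
By the first identity, the elements $gb^3g^{-1}$ with $g\in\langle b,c\rangle$ lie in $J$. Let $Q_1$ be their normal closure in $J$, and let $Q_{i+1}=[J,Q_i]$. By the second identity, the abelian group $Q_1/Q_2$ has exponent dividing $3$. For each $u\in J$, the map $q\mapsto[u,q]$ induces a homomorphism $Q_i/Q_{i+1}\to Q_{i+1}/Q_{i+2}$, and the images of these homomorphisms generate the target. So every $Q_i/Q_{i+1}$ has exponent dividing $3$. We have $z^2\in Q_1$, because $z^2$ is trivial in $\SL_2(3)$. Therefore $z^{2N}\in Q_{j+1}\le\gamma_jJ$, and $w=tz^{2N}t^{-1}$ satisfies
\begin{equation}\label{eq:deep}
w\in\gamma_j\bigl\langle\, gwg^{-1} : g\in H,\ \bar g\in S\,\bigr\rangle,
\qquad\text{where}\quad S=\{1\}\cup t\,\SL_2(3)\subset G .
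\end{equation}
Here $\bar g$ is the image of $g$ in $G$. Note that $|S|=25$, so $j>|S|^4$.

\smallskip\noindent\emph{Step 2: iteration.}
Let $\widehat M$ be the covering of the interior of $M$ with deck group $G$. Fix a base point $p\in\widehat M$ and a loop $\lambda$ at $p$ whose projection represents $w$. A conjugate $gwg^{-1}$ is represented in $\widehat M$ by a lasso that runs from $p$ to $\bar gp$, round $\bar g\lambda$, and back. Thus \eqref{eq:deep} is witnessed by a homotopy from $\lambda$ to a product of commutators of weight at least $j$ in finitely many such lassos. Choose a connected, relatively compact open set $U\subset\widehat M$ that contains the lassos, the homotopy and the finite set $Sp$.

Let $S^n$ be the set of products of $n$ elements of $S$, and put $U_n=\bigcup_{g\in S^n}gU$. These sets are connected, and they increase with $n$ because $1\in S$. Let $R_n$ be the normal subgroup of $\pi_1(U_n,p)$ generated by the loops $g\lambda$ with $g\in S^n$. Translating our homotopy by the elements of $S^n$ shows that inclusion carries $R_n$ into $\gamma_jR_{n+1}$. Since $\gamma_i(\gamma_jR)\le\gamma_{ij}R$ for every group $R$, induction gives $\lambda\in\gamma_{j^n}R_n$.

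The set $\Omega_0=\{g\in G: gU\cap U\ne\emptyset\}$ is finite, and
\[
\Omega:=\{g\in G: gU_{2n}\cap U_{2n}\neq\emptyset\}\ \subseteq\ S^{2n}\,\Omega_0\,(S^{2n})^{-1}.
\]
Hence $|\Omega|\le|\Omega_0|\,|S|^{4n}$. As $j>|S|^4$, we may fix $n$ so large that
\begin{equation}\label{eq:count}
k:=j^n>|\Omega| .
\end{equation}
Now $\lambda$ is homotopic in $U_n$ to a loop $v(c_1,\dots,c_r)$, where $v$ lies in $\gamma_k$ of the free group of rank $r$, and each $c_i$ is a loop at $p$ that is freely homotopic in $U_n$ to $h_i\lambda$ for some $h_i\in S^n$. Since $h_iU_n\subseteq U_{2n}$, there are free homotopies
\begin{equation}\label{eq:caps}
c_i\simeq h_i\cdot v(c_1,\dots,c_r)\quad\text{in } U_{2n}\qquad(1\le i\le r).
\end{equation}

\smallskip\noindent\emph{Step 3: surgery on $w$.}
After a small perturbation, the loops $c_i$ project to an embedded wedge of circles in $M$. Let $V$ be a regular neighbourhood of this wedge. We choose $V$ after the homotopies \eqref{eq:caps}, and so thin that the small moves made below keep these homotopies inside $U_{2n}$. Choose disjoint simple closed curves $\ell_1,\dots,\ell_r,\ell$ in $\partial V$ that are freely homotopic in $V$ to the projections of $c_1,\dots,c_r$ and $v(c_1,\dots,c_r)$, respectively.

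Push $\ell$ slightly out of $V$, and perform surgery on the resulting curve $\ell'$, using the framing for which the new manifold $M'$ is spin. As $\ell'$ represents the conjugacy class of $w$, we have
\[
\pi_1(M')=G,\qquad \partial M'=\partial M,\qquad \chi(M')=2 .
\]
The glued-in copy of $D^2\times S^2$ contains the sphere $\Sigma=0\times S^2$. The curve $\ell$ bounds an embedded disc $C$ whose interior misses $V$ and meets $\Sigma$ transversely in one point.

The universal cover $\widetilde{M'}$ is obtained from $\widehat M$ by surgery on the curves $g\hat\ell'$ with $g\in G$, where $\hat\ell'\subset U_n$ is the lift of $\ell'$ that runs beside the $c_i$. Let $U'\subset\widetilde{M'}$ consist of the part of $U_{2n}$ left untouched by these surgeries, together with the copies of $D^2\times S^2$ that replace the curves $h\hat\ell'\subset U_{2n}$ for $h\in S^n$. If $gU'$ meets $U'$, then $g\in\Omega$.

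By general position, the homotopies \eqref{eq:caps} can be pushed off the surgery curves and off the interiors of the lifts of $V$. We cap the $i$th homotopy with a core disc of the surgery on $h_i\hat\ell'$. This shows that $\ell_i$ bounds an immersed disc $\Delta_i$ in $M'\setminus\operatorname{int}V$ that lifts to $U'$. We take these discs to be in general position with respect to themselves, each other, $C$ and $\Sigma$.

Let $T$ be the space obtained from $V\cup C\cup\Sigma$ by attaching $r$ disjoint discs along the $\ell_i$. It is simply connected, and we have just described a map $f\colon T\to M'$ with a lift $\tilde f\colon T\to U'$. This map is injective apart from finitely many transverse double points, each of which has at least one preimage on some $\Delta_i$. Order the two preimages as $(x,x')$, with $x$ on some $\Delta_i$. Then
\begin{equation}\label{eq:colour}
\tilde f(x)=g\,\tilde f(x')\quad\text{for a unique } g\in\Omega,
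\end{equation}
and we call $g$ the \emph{colour} of the double point.

\smallskip\noindent\emph{Step 4: finger moves.}
Divide each $\Delta_i$ into an annulus $A_i$, which contains $\partial\Delta_i$ and all the points $x$ on $\Delta_i$, and a disc $\Delta_i^-$, which contains all the points $x'$ on $\Delta_i$. Then $f$ is injective on $V\cup\bigcup_iA_i$, and also on
\[
Y=C\cup\Sigma\cup\Delta_1^-\cup\dots\cup\Delta_r^- .
\]
Let $V^+\subset M'$ be the union of $V$ with thin normal disc bundles over the $A_i$. We can arrange that $f(Y)$ meets $V^+$ only in the curves $\ell$ and $\partial\Delta_i^-$, which lie in $\partial V^+$, and in the fibres $E_x$ over the points $x$. The $E_x$ are disjoint properly embedded discs in $V^+$, and each inherits a colour. Write $E$ for their union.

Attaching $2$-cells to $V^+$ along the curves $\partial\Delta_i^-$ gives a contractible space. Hence the group
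\[
\Gamma=\pi_1(V^+\setminus E)\big/\ncl{\partial\Delta_1^-,\dots,\partial\Delta_r^-}
\]
is normally generated by meridians of the discs $E_x$. For $g\in\Omega$, let $\Gamma_g$ be the normal closure of the meridians of colour $g$. The quotient of $\Gamma$ by all the subgroups $[\Gamma_g,\Gamma_g]$ is a product of $|\Omega|$ abelian normal subgroups. By Fitting's theorem it is nilpotent of class at most $|\Omega|$. On the other hand, $V\subset V^+\setminus E$, so $\ell$ represents an element of $\gamma_k\Gamma$. It follows from \eqref{eq:count} that $\ell$ becomes trivial in $\Gamma$ after imposing finitely many relations $[\mu,\mu']=1$, where $\mu$ and $\mu'$ are conjugates of meridians of the same colour.

A finger move between two sheets of a surface in a $4$-manifold changes the fundamental group of the complement by adding one relation: the meridians of the two sheets, joined by the guiding arc, commute \cite[Lecture I]{Ca86}. We can therefore realise our relations by finger moves on $E$ in the interior of $V^+$. We obtain a union $E'$ of immersed discs, in which only discs of the same colour meet, such that $\ell$ is null-homotopic in the space obtained from $V^+\setminus E'$ by attaching $2$-cells along the $\partial\Delta_i^-$. Call this null-homotopy $\delta$.

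Let $T^+$ be the simply connected space formed from disjoint copies of $V^+$ and $Y$ by gluing along $\ell$ and the $\partial\Delta_i^-$. Let $f'\colon T^+\to M'$ be the inclusion on $V^+$, and on $Y$ let it be the result of applying the finger moves to $f$. Let $\tilde f'$ be the lift that agrees with $\tilde f$ on $V$, and let $T_0\subset T^+$ be obtained by deleting $E'$ from the copy of $V^+$. We claim that
\begin{equation}\label{eq:null}
f'(y)=f'(y')\ \Longrightarrow\ \tilde f'(y)=\tilde f'(y')\qquad\text{for all } y,y'\in T_0 .
\end{equation}
Indeed, distinct points of $T_0$ with the same image must be the two preimages in $Y$ of a double point of $E'$. The discs of $Y$ that contain them have the same colour $g$. By \eqref{eq:colour}, $\tilde f'$ maps both of these discs into $g^{-1}\tilde f'(V^+)$, and this set projects injectively to $M'$. This proves \eqref{eq:null}.

The disc $C$ and the null-homotopy $\delta$ form a singular sphere in $T_0$. Let $\sigma$ be its image under $f'$, and let $\Sigma'=f'(\Sigma)$. By \eqref{eq:null}, the compact set $\sigma\cup\Sigma'$ has a lift to $\widetilde{M'}$ that is disjoint from all of its other translates. So it has a connected open neighbourhood $O\subset M'$ for which $\pi_1(O)\to\pi_1(M')$ is trivial.

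\smallskip\noindent\emph{Step 5: removing the two spheres.}
The $2$-chain $\delta$ lies in the contractible subspace $V^+\cup\bigcup_i\Delta_i^-$ of $T^+$, and $\ell$ is null-homologous in $V$. So $\sigma$ is homologous in $M'$ to the sum of $C$ and a $2$-chain in $V$. Also $\Sigma'$ is homotopic to $\Sigma$. With suitable orientations it follows that $\sigma\cdot\Sigma'=1$ and $\Sigma'\cdot\Sigma'=0$. As $M'$ is spin, $\sigma\cdot\sigma$ is even, and after adding a multiple of $\Sigma'$ in $\pi_2(O)$ we may assume that $\sigma\cdot\sigma=0$.

Represent the two classes by transverse generic immersions in $O$, adding local kinks to make their normal bundles trivial. Then the signs of the self-intersections of each sphere sum to $0$, and those of their mutual intersections sum to $1$. Every loop in $O$ is null-homotopic in $M'$, so all the double points can be paired by Whitney discs in $M'$, apart from one point of $\sigma\cap\Sigma'$.

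We now apply the $\pi_1$-null embedding theorem of Freedman and Quinn \cite[Theorem 6.1]{FQ90}, which makes no assumption on the fundamental group. It concerns two framed immersed spheres in the interior of a compact $4$-manifold, whose double points are paired by Whitney discs apart from one mutual intersection, and such that every loop in their union is null-homotopic in the manifold. Its conclusion is that the manifold is topologically s-cobordant, relative to the boundary, to one in which the two classes are represented by locally flat framed embedded spheres that meet transversely in a single point. In our case, a neighbourhood of these embedded spheres is a punctured $S^2\times S^2$, which we replace by a ball. The result is a compact topological $4$-manifold $W$ with
\[
\pi_1(W)=G,\qquad \partial W=\partial M,\qquad \chi(W)=0,
\]
and $\pi_1(\partial W)\to\pi_1(W)$ is the composite $\pi_1(\partial M)\to H\to G$.

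Finally, glue the tubular neighbourhood $D_0\times D^2$ to $W$ along $D_0\times S^1\subset\partial M$. We obtain a compact manifold $X$ with $\partial X=S^3$ and $\chi(X)=1$. The meridian $t$ normally generates $H$, hence $G$, so $X$ is simply connected. By duality $H_3(X)=0$ and $H_2(X)$ is free, so $X$ is contractible. Freedman's theorem \cite{Fr82} gives a homeomorphism $X\cong B^4$, which by coning we may take to be the identity on $S^3$. The image $D$ of $D_0\times0$ is a locally flat disc with boundary $K$ and exterior $W$. The map $\pi_1(S^3\setminus K)\to H\to G$ is onto, so $D$ is homotopy ribbon.
\end{proof}

The use of a cycle of finite groups with edge groups of coprime orders to make a relator homologically redundant is due to Bartholdi, Bridson, Mikhailov and Nicholson \cite{BBMN26}. The closest predecessor of $G$ is Ivanov's HNN extension of $\mathrm{GL}_2(3)$ \cite{Iv26}, which is the fundamental group of a non-aspherical $3$-complex that satisfies Wall's condition D2 and becomes contractible after attaching one $2$-cell. The colouring argument of Step 4 rests on Milnor's link groups \cite{Mi54}, and is adapted from the work of Freedman and Teichner on groups of subexponential growth \cite{FrT95}; see also \cite{KQ00}. Our group has exponential growth. The argument applies nevertheless because the exponent $N$ makes $j$ in \eqref{eq:deep} as large as we wish while $S$ stays fixed.

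\begin{remark}
(i) The passage from $M$ to $W$ kills the perfect subgroup $\ncl{w}$ of $H$. The $4$-dimensional plus construction of \cite[\S11.1]{FQ90} does this when the quotient is a good group. It cannot be quoted here, since $G$ contains nonabelian free groups; indeed, it has been announced in \cite{OpenAI26} that no such group is good.

(ii) Step 5 takes place in the topological category. We do not know whether the exterior of a smooth homotopy ribbon disc must be aspherical.
\end{remark}

A group is called a \emph{ribbon group} if it is the fundamental group of the exterior of a ribbon disc, and \emph{homotopy ribbon groups} are defined likewise. Ribbon groups have a combinatorial description: they are the groups with abelianisation $\Z$ that have a Wirtinger presentation of deficiency one. In their study of topologically slice knots, Friedl and Teichner \cite{FT05} raised the question whether every homotopy ribbon group is a ribbon group.

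To answer it we use a theorem of Howie \cite{Ho81}, as Ivanov does in \cite{Iv26}: if $Z$ is a connected $2$-complex, finite or infinite, with $H_2(Z)=0$ and $H_1(Z)$ torsion-free, then every element of finite order in $\pi_1(Z)$ lies in a finitely generated perfect subgroup.

\begin{corollary}\label{cor:ribbon}
The homotopy ribbon group $G$ of Theorem \ref{thm:disc} is not the fundamental group of any $2$-complex $Z$ with $H_2(Z)=0$. Therefore $G$ is not a ribbon group, and $W$ is not homotopy equivalent to a $2$-complex.
\end{corollary}

In particular, $W$ is not homeomorphic to a handlebody with handles of index at most two, so $D$ is not topologically equivalent to a handle-ribbon disc. Homology does not detect this. Since $\pi_1(\partial W)\to G$ is onto, duality gives $H_i(\widetilde W)=0$ and $H^i(W;A)=0$ for all $i\ge3$ and all $\Z G$-modules $A$. Thus Wall's D2 problem has a negative answer already for compact $4$-dimensional submanifolds of $B^4$.

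\begin{proof}
We have $H_1(G)=\Z$ and $G$ has torsion. So by Howie's theorem, the first assertion follows once we show that every finitely generated perfect subgroup $P\le G$ is trivial.

The subgroup $P$ lies in the kernel of $G\to\Z$. Writing $u_i=t^{-i}ut^i$, we have $z_i=a_{i+1}$, and this kernel is the fundamental group of the line of groups
\[
\cdots\ *_{\langle a_i\rangle}\ \langle a_i,b_i\rangle\ *_{\langle b_i\rangle}\ \langle b_i,c_i\rangle\ *_{\langle a_{i+1}\rangle}\ \langle a_{i+1},b_{i+1}\rangle\ *_{\langle b_{i+1}\rangle}\ \cdots .
\]
Being finitely generated, $P$ lies in the group of a finite segment of this line. We argue by induction on the length of the segment. The vertex groups are solvable, which starts the induction.

As $S_3=C_3\rtimes\langle a\rangle$ and $\SL_2(3)=Q_8\rtimes\langle b\rangle$, each vertex group retracts onto the edge group on its left, with kernel $C_3$ or the quaternion group $Q_8$. So the group of a segment retracts onto that of the segment with its last vertex removed. By induction $P$ has trivial image, and so lies in the kernel $L$ of this retraction. Now $L$ acts with trivial edge stabilisers on the Bass--Serre tree of the last edge, and is therefore a free product of a free group and copies of $C_3$ or of $Q_8$. Such a group has a homomorphism to $C_3$ or $Q_8$ that is injective on the finite factors, and the kernel of this homomorphism is free. Thus $P$ is a perfect subgroup of a free group, and is trivial.

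The exterior of a slice disc has the homology of a circle, by Alexander duality, and the exterior of a ribbon disc is homotopy equivalent to a $2$-complex. The remaining assertions follow.
\end{proof}

\subsection*{Declaration of AI usage}
The arguments and the text of this paper were produced by Claude, an AI model. They have not been independently checked. No computer calculation is used.

\end{document}
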